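# A sharp quadratic bound for critical sets in periodic homogenization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lin and Shen proved that the $r$-neighborhood of the critical set of a solution of $\operatorname{div}(A(x/\varepsilon)\nabla u)=0$ has volume at most $C(N)r^2$, where $C(N)$ is a non-explicit function of the doubling index $N$. We prove the optimal bound $CN^2r^2$ for all $r\ge\varepsilon$, assuming only Hölder instead of Lipschitz coefficients. For Lipschitz coefficients we obtain an explicit bound at every scale. For harmonic functions, the quadratic bound holds for all $r$.

## 1. Introduction

Let $d\ge2$. Let $A$ be a measurable real matrix field, not necessarily symmetric, which is periodic with respect to a lattice $\Gamma$ and satisfies
$$\lambda|\xi|^2\le A\xi\cdot\xi,\qquad |A\xi|\le\lambda^{-1}|\xi|.\tag{1.1}$$
Let $\chi$ be the corrector, $\widehat A=(\hat a_{jk})$ the homogenized matrix, and $\widehat A_s$ its symmetric part. Put
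$$\ell^\varepsilon_\xi(x)=\xi\cdot(x+\varepsilon\chi(x/\varepsilon)),\qquad E_r=\{x:\widehat A_s^{-1}x\cdot x<r^2\}.$$
Throughout, $0<\varepsilon\le1$, $N\ge1$, and $u$ is a nonconstant weak solution of $\operatorname{div}(A(x/\varepsilon)\nabla u)=0$ in $E_2$ with
$$u(0)=0,\qquad \frac1{|E_2|}\int_{E_2}u^2\le \frac{4^N}{|E_1|}\int_{E_1}u^2.\tag{1.2}$$
We write $\mathcal C(u)=\{\nabla u=0\}$, and $B_r(Z)$ for the $r$-neighborhood of a set $Z$.

### Previous results

Lin and Shen [LS1] (and [LS2] for $d=2$) considered Lipschitz $A$ with
$$\det(I+\nabla\chi)\ge\mu>0.\tag{1.3}$$
The main theorem of [LS1] states that $|B_r(\mathcal C(u)\cap E_{1/2})|\le C(N)r^2$, uniformly in $\varepsilon$. The constant comes from compactness arguments. Chen [C] proved a parabolic analogue for singular sets. Explicit doubling inequalities appear in [KZZ, AKS2], but I know of no explicit bound for critical sets that is uniform in $\varepsilon$.

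For non-oscillating Lipschitz coefficients, Naber and Valtorta [NV] proved the bound $e^{CN^2}r^2$. For harmonic functions, Shen and Zhuge [SZ] bounded the Hausdorff measure $\mathcal H^{d-2}$ of the critical set by $CN^2\log^2(N+2)$. Foster, Greilhuber, Jiang and Wang [FGJW] then proved the sharp Hausdorff bound $CN^2$. These two papers also describe a quasipolynomial bound and a sharp planar effective bound of Foster, and unpublished non-sharp bounds of Foster–Greilhuber–Malinnikova–Nazarov and Wang–Zhu.

### New results

**Theorem 1.** *Assume (1.1)–(1.3).*

*(a) If $A$ is Hölder continuous, then*
$$|B_r(\mathcal C(u)\cap E_1)|\le CN^2r^2\qquad\text{for all }\varepsilon\le r\le1.$$

*(b) If $A$ is Lipschitz, then $|B_r(\mathcal C(u)\cap E_1)|\le \exp(e^{CN})\,r^2$ for all $0<r\le1$. Consequently $\mathcal H^{d-2}(\mathcal C(u)\cap E_1)\le\exp(e^{CN})$.*

*The constants depend only on $d,\lambda,\Gamma,\mu$ and the Hölder or Lipschitz bounds of $A$.*

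Part (a) follows from a statement that needs neither continuity of $A$ nor (1.3). Call $x$ *$(\delta,r)$-regular* if $B_r(x)\subset E_2$ and, for some $\xi\ne0$,
$$\frac1{|B_r|}\int_{B_r(x)}|\nabla u-\nabla\ell_\xi^\varepsilon|^2\le\delta^2|\xi|^2.$$

**Theorem 2.** *Assume only (1.1) and (1.2). For $0<\delta\le1$ and $\varepsilon\le r\le1$, the points of $E_1$ that are not $(\delta,r)$-regular can be covered by $C\delta^{-3}N^2r^{2-d}$ balls of radius $r$, where $C=C(d,\lambda,\Gamma)$.*

**Corollary 3.** *If $u$ is harmonic in $B_2$ and satisfies (1.2), then for all $0<r\le1$,*
$$|B_r(\mathcal C(u)\cap B_1)|+\big|\{x\in B_1: r|\nabla^2u(x)|>|\nabla u(x)|\}\big|\le C_dN^2r^2.$$

Letting $r\to0$ recovers the unweighted Hausdorff bound of [FGJW]. Corollary 3 is stronger than that bound, because Hausdorff measure does not control neighborhoods at a fixed radius. To my knowledge it is new for $d\ge3$.

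**Sharpness.** Let $d\ge3$, $A=I$ and $u=e^{\sqrt2nx_3}\sin(nx_1)\sin(nx_2)$. Then (1.2) holds with $N=Cn$, and $\mathcal C(u)=\{x_1,x_2\in\frac\pi n\mathbb Z\}$. The volume in Theorem 1(a) is at least $c\min(1,N^2r^2)$. So the estimate is optimal in both $N$ and $r$. As observed in [LS1], invertibility of $I+\nabla\chi$ is necessary: otherwise some $\ell^\varepsilon_\xi$ has a critical point in every period cell.

I do not claim that (b) is sharp. A quadratic bound for all $r<\varepsilon$ would include, at $\varepsilon=1$, Lin's conjectured $N^2$ bound for these Lipschitz operators.

**Method.** We interpolate the lattice translates of $u$ by a polynomial $w$ with values in an exponentially weighted $L^2$ space. The weight gives a pointwise bound $|\nabla^2w|\le K|\nabla w|$, with $K$ a small multiple of $1/r$. We then prove
$$\int\big(|\nabla^2w|/|\nabla w|\big)^3\le CKN^2.$$
The Hopf-lemma inequality and the quadratic cancellation in Steps 1–2 of Section 2 are adapted from [FGJW], and are reproved here. The main new step is a cubic cancellation, in the spirit of M. Riesz's proof of the conjugate function theorem. It controls the whole Hessian and absorbs the homogenization error. The use of lattice differences goes back to [MS] and to the large-scale analyticity theory of [AKS1].

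## 2. A cubic estimate for almost harmonic polynomials

Tensor norms are Euclidean, and Hermitian at complex points. In this section constants depend only on $d$.

**Proposition 4.** *There is $\delta_0(d)>0$ with the following property. Let $w$ be a polynomial on $\mathbb R^d$, of any degree, with values in a real Hilbert space $H$. Let $1\le N\le K$, and suppose that*

1. *$|\nabla w(z)|\le1$ for $z\in\mathbb C^d$ with $|z|\le8$, and $\max_{\overline B_1}|\nabla w|\ge e^{-N}$;*
2. *$|\nabla^2w|\le K|\nabla w|$ in $B_4$;*
3. *$K|\Delta w|+|\nabla\Delta w|\le\delta_0|\nabla^3w|+|\nabla w|$ in $B_4$.*

*Then*
$$\int_{B_1}\Big(\frac{|\nabla^2w|}{|\nabla w|}\Big)^3\le CKN^2.$$

**Proof.** Put $W=\nabla w$, with values in $H^d$. By (1), (2) and Gronwall's inequality, $W\ne0$ in $B_4$. Define
$$f=\log|W|,\quad S=\frac W{|W|},\quad p=\nabla f,\quad g=\frac{|\nabla W|}{|W|},\quad g_2=\frac{|\nabla^2W|}{|W|},\quad\omega=\frac{|\Delta w|}{|W|}.$$
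Then $g^2=|p|^2+|\nabla S|^2$ and $g\le K$. Let $s$ be the second largest singular value of $\nabla S:\mathbb R^d\to H^d$.

Fix $\varphi=\zeta^3$, where $\zeta\in C_c^\infty(B_2)$, $0\le\zeta\le1$, and $\zeta=1$ on $B_1$. Set
$$X=\int\varphi g^3,\qquad \mathcal R=\int(\varphi g+|\nabla\varphi|)\,\omega.$$
We write $\mathbb E$ for the average over $\theta\in\mathbb S^{d-1}$.

**Step 0: the size of $f$.** Choose $x_0\in\overline B_1$ with $|W(x_0)|\ge e^{-N}$. The polynomial $\psi(z)=\langle W(x_0+z\theta),S(x_0)\rangle$ is bounded by $1$ for $|z|\le7$, and $|\psi(0)|\ge e^{-N}$. By Jensen's formula it has at most $CN$ zeros $z_j$ in $|z|\le6$. Dividing by their Blaschke factors and applying Harnack's inequality gives
$$0\ge f(x_0+t\theta)\ge\log|\psi(t)|\ge\sum_j\log|t-z_j|-CN\qquad(-5\le t\le5).$$
Integrating in polar coordinates gives $\|f\|_{L^q(B_4)}\le C_qN$ for every $q<\infty$.

Let $F$ be $f$ times a fixed cutoff in $C_c^\infty(B_4)$ that equals $1$ on $B_3$. Since $|f|\le N+5K$ in $B_4$,
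$$\|F\|_{L^q}\le C_qN,\qquad\|\nabla F\|_\infty\le CK.\tag{2.1}$$

**Step 1: the Hopf inequality.** Let $V(t,y)$ be the Poisson extension of $t\mapsto F(x+t\theta)$ to $y>0$, and put $T_\theta(x)=V_y(0,0)$. Thus $T_\theta=-|\partial_\theta|F$, where $|\partial_\theta|$ is the Fourier multiplier with symbol $|\theta\cdot\xi|$. We claim that
$$T_\theta+b_\theta\ge|\partial_\theta S|\ \text{ in }B_2,\qquad b_\theta(x):=C\Big(1+\int_{\mathbb R}|F(x+t\theta)|\,dt\Big).\tag{2.2}$$

Write $\partial_\theta S(x)=|\partial_\theta S(x)|S'$ with a unit vector $S'\perp S(x)$. Using the bilinear extension of the inner product, put
$$\mathcal L(z)=\log|\langle W(x+z\theta),S(x)-iS'\rangle|.$$
This function is subharmonic and at most $1$ on the upper unit half-disc. It satisfies $\mathcal L\le V$ on $[-1,1]$, with equality at $0$, and $\mathcal L_y(0)=|\partial_\theta S(x)|$.

Hence $\mathcal L-V$ lies below the harmonic function with boundary values $0$ on the diameter and $1+|V|$ on the arc. Comparing normal derivatives at $0$ gives
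$$|\partial_\theta S(x)|-T_\theta(x)\le\frac2\pi\int_0^\pi\big(1+|V(\cos\alpha,\sin\alpha)|\big)\sin\alpha\,d\alpha.$$
Since $y|V(t,y)|\le\int|F(x+t'\theta)|\,dt'$, this proves (2.2).

The function $b_\theta$ is constant on lines parallel to $\theta$. By Hölder's inequality and (2.1), for every $x$,
$$\mathbb E\,b_\theta(x)^2\le C+C\int F(x')^2|x-x'|^{1-d}\,dx'\le CN^2.\tag{2.3}$$

**Step 2: quadratic cancellation.** Put $e_\theta=T_\theta-|\partial_\theta S|$. We show that
$$\int\varphi\,(s^2+\mathbb E e_\theta^2)\le C(N^2+\mathcal R).\tag{2.4}$$

Let $a=\mathbb E|\theta_1|$ and $G=a^{-1}\mathbb ET_\theta=-(-\Delta)^{1/2}F$. Then
$$\Big|\int\varphi\,(G^2-|\nabla F|^2)\Big|+\Big|\int\varphi\,(T_\theta^2-(\partial_\theta F)^2)\Big|\le C\|F\|_2^2\le CN^2.\tag{2.5}$$
Indeed, as a quadratic form in $\widehat F$, the first integral has kernel a constant times $(|\xi||\eta|-\xi\cdot\eta)\widehat\varphi(\eta-\xi)$. Since $0\le|\xi||\eta|-\xi\cdot\eta\le\frac12|\xi-\eta|^2$, Young's convolution inequality applies. For the second integral, use the same inequality with $\theta\cdot\xi$ and $\theta\cdot\eta$.

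Direct differentiation gives
$$|\nabla S|^2-|p|^2=\Delta f-|W|^{-2}\sum_i\langle\partial_iw,\partial_i\Delta w\rangle.$$
Multiplying by $\varphi$ and integrating both terms on the right by parts, we get
$$\Big|\int\varphi\,(|\nabla S|^2-|p|^2)\Big|\le C(N+\mathcal R).\tag{2.6}$$

Integration along lines gives $\int\varphi b_\theta T_\theta=-\int b_\theta F\,|\partial_\theta|\varphi$. By (2.1) and (2.3), its average in $\theta$ is $O(N^2)$. Therefore (2.3), (2.5) and (2.6) yield
$$\int\varphi\,\mathbb E\big[(T_\theta+b_\theta)^2-|\partial_\theta S|^2\big]\le C(N^2+\mathcal R).$$
By (2.2), the bracket is at least $(e_\theta+b_\theta)^2$. Together with (2.3), this proves the bound for $e_\theta$ in (2.4).

Next put $\mathfrak m=a^{-1}\mathbb E|\partial_\theta S|$. Averaging (2.2) gives $0\le\mathfrak m\le G+CN$ in $B_2$. Also $|\int\varphi G|=|\int F(-\Delta)^{1/2}\varphi|\le CN$. So (2.5) and (2.6) give
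$$\int\varphi\,(\mathfrak m^2-|\nabla S|^2)\le C(N^2+\mathcal R).$$

It remains to check that $\mathfrak m^2-|\nabla S|^2\ge cs^2$. We may assume $\nabla S\neq0$. Let $t_1\ge t_2\ge\cdots$ be the squared singular values of $\nabla S/|\nabla S|$, so that $\sum t_j=1$ and $t_1\ge1/d$. Then
$$\sum_jt_j\theta_j^2-\Big(\sum_jt_j|\theta_j|\Big)^2=\sum_{i<j}t_it_j(|\theta_i|-|\theta_j|)^2.$$
It follows that
$$\Big(\sum_j t_j\theta_j^2\Big)^{1/2}\ge\sum_j t_j|\theta_j|+\tfrac12t_1t_2(|\theta_1|-|\theta_2|)^2.$$
Averaging gives $\mathfrak m\ge(1+ct_2)|\nabla S|$. This completes the proof of (2.4).

**Step 3: a positive cubic expression.** At a fixed point, the singular value decomposition gives $\partial_iS=\xi_iS'+O(s)$, where $\xi\in\mathbb R^d$, $|\xi|\le|\nabla S|$, and $S'\perp S$ is a unit vector in $H^d$. Thus
$$\partial_{ij}w/|W|=p_iS_j+\xi_iS_j'+O(s).$$
Put $\sigma=s+\omega$, and write $p\cdot S=\sum p_iS_i\in H$. Taking the trace gives $p\cdot S+\xi\cdot S'=O(\sigma)$. Contracting the identity $\partial_{ij}w=\partial_{ji}w$ with $\xi_i$ then gives
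$$(p\cdot\xi)S_j+|\xi|^2S_j'=p_j(\xi\cdot S)-\xi_j(p\cdot S)+O(\sigma|\xi|).$$
The left side has norm at least $|\xi|^2$ in $H^d$. The matrix $p\otimes\xi-\xi\otimes p$ has operator norm at most $|p||\xi|$. Hence $|\xi|\le|p|+C\sigma$.

Exchanging the roles of $(p,S)$ and $(\xi,S')$ gives $|p|\le|\xi|+C\sigma$. Since $g^2=|p|^2+|\xi|^2+O(s^2)$, both $|p|$ and $|\xi|$ equal $g/\sqrt2+O(\sigma)$.

Let $h^0_\theta=|\theta\cdot\xi|+i\,\theta\cdot p$ and $a'=\mathbb E(|\theta_1|\theta_2^2)$. Comparison with Gaussian moments shows that $\mathbb E|\theta_1|^3=2a'$. Rotating $\xi$ onto the first axis, we obtain
$$\begin{aligned}-\mathbb E\operatorname{Re}\big[(h_\theta^0)^3\big]&=\mathbb E\big[3|\theta\cdot\xi|(\theta\cdot p)^2-|\theta\cdot\xi|^3\big]\\&\ge a'|\xi|\,(3|p|^2-2|\xi|^2)\ \ge\ cg^3-Cg^2\sigma.\end{aligned}\tag{2.7}$$

**Step 4: cubic cancellation.** Put $h_\theta=T_\theta+i\partial_\theta F$. On each line parallel to $\theta$, this is the boundary value of the holomorphic function $h=V_y+iV_t$. By (2.1), $|\operatorname{Im}h|\le CK$ in the upper half-plane.

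Let $\Lambda=MK$, with $M=M(d)$ large enough that $|\operatorname{Im}h|\le\Lambda/2$. Define
$$\Phi(z)=-\frac{z^3}{1+z^2/\Lambda^2}.$$
On the strip $|\operatorname{Im}z|\le\Lambda/2$ we have $|\Lambda^2+z^2|\ge c(\Lambda^2+|z|^2)$. So $\Phi$ is holomorphic there, and
$$|\Phi(z)|\le C\Lambda|z|^2,\qquad|\Phi'(z)|\le C\min(|z|^2,\Lambda^2),\qquad|\Phi(z)+z^3|\le C|z|^5/\Lambda^2.$$

In $B_2$, the difference $e'=h_\theta-h_\theta^0$ is real, $|e'|\le|e_\theta|+Cs$, and $|h^0_\theta|\le g\le K$. Hence
$$|\Phi(h_\theta)+(h_\theta^0)^3|\le CM^{-2}g^3+Cg^2|e'|+C\Lambda|e'|^2.$$
Fix $M$ large. Combining this with (2.7), Young's inequality and $g\le K$, we get
$$\mathbb E\operatorname{Re}\Phi(h_\theta)\ge cg^3-CK\big(s^2+\mathbb Ee_\theta^2+g\omega\big).\tag{2.8}$$

On a line parallel to $\theta$, extend $\varphi$ to the upper half-plane by
$$\widetilde\varphi(t,y)=\beta(y)\big(\varphi+iy\varphi'-\tfrac12y^2\varphi''\big),$$
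where $\beta$ is a cutoff equal to $1$ near $0$ and vanishing for $y\ge1$. Then $|\bar\partial\widetilde\varphi|\le Cy^2$. Plancherel's theorem gives $\|h(\cdot+iy)\|_2\le Cy^{-1}\|F\|_{L^2(\text{line})}$. Since $\Phi(h)$ is holomorphic, Stokes' theorem yields
$$\Big|\int\varphi\,\Phi(h_\theta)\,dt\Big|\le CK\int_0^1\!\!\int_{\mathbb R} y^2|h|^2\,dt\,dy\le CK\|F\|^2_{L^2(\text{line})}.$$
Integrate over all lines and average in $\theta$. With (2.8) and (2.4), this gives
$$X\le CK(N^2+\mathcal R).\tag{2.9}$$

**Step 5: absorbing the error.** We claim that
$$J:=\int(\varphi g+|\nabla\varphi|)\,g_2\le C(1+X).\tag{2.10}$$
Define
$$Z=(|\nabla W|^2+|W|^2)^{1/2},\qquad Y_i=\sum_j\langle\partial_{ij}W,\partial_jW\rangle-\langle\Delta W,\partial_iW\rangle.$$
Then $\operatorname{div}Y=|\nabla^2W|^2-|\Delta W|^2$.

Put $q=\sqrt{1-1/d}$. A symmetric matrix $B$ satisfies $|Be|\le q|B|+|\operatorname{tr}B|$ for unit vectors $e$; this is the algebra behind the refined Kato inequality. Apply it to the components of $\nabla^2W$, and use $|\Delta W|\le\delta_0|\nabla^2W|+|W|$ from (3). This gives
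$$\max\big(|Y|/Z,\ |\nabla Z|\big)\le(q+2\delta_0)|\nabla^2W|+2|W|.$$
For small $\delta_0$ it follows that
$$Z\operatorname{div}(Y/Z)\ge\tfrac1{2d}|\nabla^2W|^2-C|W|^2.$$

Multiply by $\varphi/(Z|W|)$ and integrate by parts. With $\gamma=Z/|W|=\sqrt{1+g^2}$, we obtain
$$\int\varphi\,\frac{g_2^2}\gamma\le C+C\int(\varphi g+|\nabla\varphi|)(g_2+1)\le C(J+1+X).$$
Since $|\nabla\varphi|\le C\varphi^{2/3}$, we also have
$$\int_{\{\varphi>0\}}(\varphi g+|\nabla\varphi|)^2\frac\gamma\varphi\le C\int(\varphi\gamma^3+\varphi^{1/3}\gamma)\le C(1+X).$$
Cauchy–Schwarz now gives $J^2\le C(1+X)(J+1+X)$, which proves (2.10).

By (3), $K\omega\le\delta_0g_2+1$. Hence $K\mathcal R\le C\delta_0X+C(1+X^{1/3})$. Insert this in (2.9), noting that $X<\infty$. If $\delta_0$ is small enough, we conclude that $X\le CKN^2$. ∎

## 3. Lattice differences

After a linear change of variables we may assume $\Gamma=\mathbb Z^d$. The sets $E_r$ remain concentric ellipsoids of controlled size and shape. Constants now depend on $d,\lambda$ and the original lattice. We use Caccioppoli's inequality and the De Giorgi–Moser local estimates freely.

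Normalize $\sup_{E_{3/2}}|u|=1$. Local boundedness and (1.2) give
$$\operatorname{osc}_{E_1}u\ge e^{-CN}.\tag{3.1}$$
If $h$ is a period of the coefficients and $v$ is a solution, then $D_hv=v(\cdot+h)-v$ is also a solution.

**Lemma 5.** *Let $v$ be a solution in $B_\rho(x)$ with $|v|\le1$. If $h_1,\dots,h_k$ are periods of length at most $l$, and $kl\le\rho/8$, then*
$$|D_{h_1}\cdots D_{h_k}v|\le(Ckl/\rho)^k\quad\text{in }B_{\rho/2}(x).$$

**Proof.** If $|h|\le t/4$, then
$$|D_hv(y)|\le Ct^{-d/2}\|D_hv\|_{L^2(B_{t/4}(y))}\le C|h|t^{-d/2}\|\nabla v\|_{L^2(B_{t/2}(y))}\le\frac{C|h|}t\sup_{B_t(y)}|v|.$$
Iterate with $t=\rho/(2k)$. ∎

**Lemma 6.** *For each small $\sigma>0$ there is $C_\sigma$ such that, if $\varepsilon\le1/(C_\sigma N)$, then $\operatorname{osc}_{B_\sigma(x)}u\ge e^{-C_\sigma N}$ for all $x\in E_1$.*

**Proof.** Let $v=(u-u(x))/2$ and let $s_0$ be a small constant. Suppose $y,y'\in E_1$, $|y-y'|\le s_0$ and $0<t\le s_0$. We claim that, for integers $1\le m\le c_t/\varepsilon$,
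$$\sup_{B_{t/4}(y')}|v|\le C_t^m\sup_{B_t(y)}|v|+2^{-m}.\tag{3.2}$$

Put $n=m\lceil4s_0/t\rceil$. If $c_t$ is small, there is $h\in\varepsilon\mathbb Z^d$ with $|nh-(y'-y)|\le t/4$. Then $n|h|\le2s_0$ and $m|h|\le t/2$. Every point of $B_{t/4}(y')$ has the form $a+nh$ with $a\in B_{t/2}(y)$, and
$$v(a+nh)=\sum_{k=0}^n\binom nkD_h^kv(a).$$
The terms with $k\le m$ contribute at most $3^n\sup_{B_t(y)}|v|$. By Lemma 5, each remaining term is at most $(Cn|h|)^k\le2^{-k}$. This proves (3.2).

By (3.1), $|v(x^*)|\ge e^{-CN}$ at some $x^*\in E_1$. Join $x$ to $x^*$ by a bounded number of steps of length at most $s_0$, and use the radius $4^{-j}\sigma$ at the $j$-th point. Apply (3.2) successively, starting from $x^*$. At each step take $m$ to be a large enough multiple of $N$ that $2^{-m}$ is at most half of the lower bound already obtained. ∎

In the next two lemmas the coefficients are $\mathbb Z^d$-periodic, and $\ell_\xi=\ell^1_\xi$. Write $Q_t=(-t,t)^d$ and $D_j=D_{e_j}$. Let $D^kv$ be the collection of differences of order $k$, and put $\widehat A:D^2=\sum\hat a_{jk}D_jD_k$. Norms with a set as subscript are $L^2$ norms.

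**Lemma 7.** *Let $v$ be a solution in $Q_{13}$, and let $\xi_j$ be the mean of $D_jv$ on $Q_2$. Then*
$$\|\nabla v\|_{Q_2}\le C\|Dv\|_{Q_6},\tag{3.3}$$
$$\|\nabla v-\nabla\ell_\xi\|_{Q_2}\le C\|D^2v\|_{Q_{10}},\tag{3.4}$$
$$\|\widehat A:D^2v\|_{Q_2}\le C\|D^3v\|_{Q_{10}}.\tag{3.5}$$

**Proof.** The integer translates of $\eta(y)=\prod_j(1-|y_j|)_+$ sum to $1$. The function $P=\sum_{z\in\mathbb Z^d}(\eta v)(\cdot+z)$ is periodic, and $P-v=\sum_z\eta(\cdot+z)D_zv$. Hence
$$\|\nabla(P-v)\|_{Q_2}\le C\|Dv\|_{H^1(Q_5)}\le C\|Dv\|_{Q_6}.$$
Let $\bar P$ be the mean of $P$. Periodicity and the equation for $v$ give
$$\int_{(0,1)^d}A\nabla P\cdot\nabla P=\int A\nabla P\cdot\nabla\big(\eta(P-\bar P)\big)=\int A\nabla(P-v)\cdot\nabla\big(\eta(P-\bar P)\big).$$
By Poincaré's inequality, $\|\nabla P\|_{Q_2}\le C\|\nabla(P-v)\|_{Q_2}$. This proves (3.3).

Apply (3.3) to $v-\ell_\xi$, whose differences are $D_jv-\xi_j$. Poincaré's inequality and translates of (3.3) give
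$$\|D_jv-\xi_j\|_{Q_6}\le C\|\nabla D_jv\|_{Q_6}\le C\|D^2v\|_{Q_{10}}.$$
This proves (3.4).

For (3.5), put $\eta_k(y)=\mathbf 1_{(-1,0)}(y_k)\prod_{j\ne k}(1-|y_j|)_+$. Since $\partial_k\eta=\eta_k-\eta_k(\cdot-e_k)$, testing the equation with $\eta$ gives
$$\sum_k\int\eta_k\,e_k\cdot A\nabla D_kv=0.$$
The translates of $\eta_k$ also sum to $1$, so $\int\eta_kA\nabla\ell_{\xi'}=\widehat A\xi'$ for every $\xi'$. Let $B_{jk}$ be the mean of $D_jD_kv$ on $Q_2$. Applying (3.4) to each $D_kv$ gives
$$\Big|\sum_{j,k}\hat a_{kj}B_{jk}\Big|\le C\|D^3v\|_{Q_{10}}.$$
Finally, $\|D_jD_kv-B_{jk}\|_{Q_2}\le C\|D^3v\|_{Q_6}$ by Poincaré's inequality and (3.3). ∎

For $0<\kappa\le1$ and an integer $R\ge20$, let $H$ be the Hilbert space with norm
$$\|v\|_H^2=\int_{Q_R}v^2e^{-2\kappa|y|_1}\,dy,\qquad|y|_1=\sum_j|y_j|.$$
Until $\kappa$ is fixed, constants $C$ are independent of $\kappa$. We write $\mathrm{Err}$ for any quantity bounded by $C_\kappa e^{-c_\kappa R}$. Such a quantity absorbs fixed powers of $R$.

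**Lemma 8.** *If $v$ is a solution in $Q_{2R}$ with $|v|\le1$, then*
$$\|Dv\|_H\le C\kappa\|v\|_H+\mathrm{Err},\tag{3.6}$$
$$\|\widehat A:D^2v\|_H\le C\|D^3v\|_H+\mathrm{Err},\tag{3.7}$$
$$\|v\|_H\le C_\kappa\Big(\Big|\int_{Q_2}v\Big|+\|Dv\|_H\Big)+\mathrm{Err}.\tag{3.8}$$

**Proof.** Let $\psi$ be $e^{-\kappa|y|_1}$ times a cutoff that equals $1$ on $Q_{R+1}$ and is supported in $Q_{R+2}$. Caccioppoli's inequality gives
$$\|Dv\|_H\le C\|\psi\nabla v\|_2\le C\|v\nabla\psi\|_2\le C\kappa\|v\|_H+\mathrm{Err}.$$
Summing weighted squares of the translates of (3.5) gives (3.7). In the same way, (3.3) gives $\|\nabla v\|_H\le C\|Dv\|_H+\mathrm{Err}$.

In one dimension, integration by parts gives
$$\int_{-R}^R|\phi-\phi(0)|^2e^{-2\kappa|t|}\,dt\le\kappa^{-2}\int_{-R}^R|\phi'|^2e^{-2\kappa|t|}\,dt.$$
The resulting Poincaré inequality passes to product measures. So $\|v-\bar v\|_H\le\kappa^{-1}\|\nabla v\|_H$, where $\bar v$ is the weighted mean. Since $|\bar v|\le|\int_{Q_2}v|+C\|v-\bar v\|_H$, (3.8) follows. ∎

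## 4. Proof of Theorem 2

Fix $x_0\in E_1$ and a positive integer multiple $\varepsilon'$ of $\varepsilon$. Put
$$U(y)=u(x_0+\varepsilon'y),\qquad R=\lfloor c_1/\varepsilon'\rfloor.$$
Then $U$ solves an equation with $\mathbb Z^d$-periodic coefficients having the same $\lambda$ and the same $\widehat A$. Up to additive constants, its functions $\ell_\xi$ are rescalings of the $\ell^\varepsilon_\xi$. By Lemma 5, if $c_1$ is small,
$$|D^\alpha U|\le(|\alpha|/R)^{|\alpha|}\le1\quad\text{on }Q_{3R},\qquad|\alpha|\le R,\tag{4.1}$$
with the convention $0^0=1$. In Steps 1–3 we assume $R\ge C_*N$, where the large constant $C_*$ is chosen last.

**Step 1: interpolating the translates.** Let $m=\lfloor R/(60d)\rfloor$ and $z_0=(-m,\dots,-m)$. Define the $H$-valued polynomial
$$w(x)=\sum_{\alpha\in\{0,\dots,2m\}^d}\binom{x-z_0}{\alpha}\,D^\alpha U(z_0+\cdot).$$
By Newton's formula, $w(z)=U(z+\cdot)$ for $z\in\mathbb Z^d$ with $|z|_\infty\le m$.

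For complex $x$ with $|x|_\infty\le m$, the binomial coefficient above has modulus at most $(4m)^{|\alpha|}/\alpha!$. Applying $D^\beta$ in $x$ replaces its lower index $\alpha$ by $\alpha-\beta$. We use (4.1), together with $(j+k)^{j+k}\le e^{j+k}j^jk^k$ and $j^j\le e^jj!$. For $|\beta|=k\le2dm$ this gives
$$|D^\beta w(x)|\le C_\kappa\Big(\frac{ek}R\Big)^k\sum_{j\ge0}\Big(\frac{4de^2m}R\Big)^j\le C_\kappa10^{-k}.\tag{4.2}$$
Differences of order greater than $2dm$ vanish. The case $k=0$ and Cauchy's estimate give
$$|\nabla w(x)|\le C_\kappa/R\qquad(x\in\mathbb C^d,\ |x|_\infty\le m/2).\tag{4.3}$$

**Step 2: differential inequalities.** For $z\in\mathbb Z^d$ with $|z|_\infty\le m/2$, put
$$a_k=a_k(z)=\max_{|\beta|=k}|D^\beta w(z)|.$$
If $|\beta|\le m/2$, then $D^\beta w(z)=D^\beta U(z+\cdot)$. Use (3.6) when $k+1\le m/2$, and (4.2) otherwise. This gives, uniformly in $k$,
$$a_{k+1}\le C\kappa\,a_k+\mathrm{Err}.\tag{4.4}$$
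We require $C\kappa\le1/2$.

Consider the finite expansion
$$w(z+t)=\sum_\beta\binom t\beta D^\beta w(z).\tag{4.5}$$
Let $|t|_\infty\le1$ and $|\alpha|=k\le3$. Cauchy's estimate on the polydisc of radius $2$ gives $|\partial^\alpha\binom t\beta|\le C(1+|\beta|)^d$. If $|\beta|\le k$, this derivative equals $1$ for $\beta=\alpha$ and $0$ otherwise. So (4.4) yields
$$|\partial^\alpha w(z+t)-D^\alpha w(z)|\le Ca_{k+1}+\mathrm{Err}.\tag{4.6}$$
For small $\kappa$ it follows that
$$C^{-1}a_k-\mathrm{Err}\le|\nabla^kw(z+t)|\le Ca_k+\mathrm{Err},\qquad k=1,2,3.\tag{4.7}$$

Let $L_0=\sum\hat a_{jk}\partial_j\partial_k$. Apply (3.7) to $U(z+\cdot)$ and to its first differences, and use (4.6). At $z+t$ we obtain
$$|L_0w|\le Ca_3+\mathrm{Err},\qquad|\nabla L_0w|\le Ca_4+\mathrm{Err}.$$
By (4.4) and (4.7), at every real $x$ with $|x|_\infty\le m/2$,
$$|\nabla^2w|\le C\kappa|\nabla w|+\mathrm{Err},\qquad\kappa|L_0w|+|\nabla L_0w|\le C\kappa|\nabla^3w|+\mathrm{Err}.\tag{4.8}$$

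The constant $C$ here does not depend on $\kappa$. We now fix $\kappa$, small in terms of this constant, the ellipticity and $\delta_0$. From here on, constants may depend on $\kappa$ unless stated otherwise.

Fix $c_0>0$ so small that, for large $R$, all the error terms above, and also $e^{-\kappa m/16}$, are at most
$$\tau:=e^{-c_0R}.$$

**Step 3: applying Proposition 4.** Put $\Theta=\widehat A_s^{1/2}$, $\rho=c_2R$ and $\Omega_t=\rho\,\Theta B_t$. Choose $c_2$ so small that $\rho\Theta$ maps the complex ball of radius $8$ into $\{|x|_\infty\le m/4\}$, and $\operatorname{diam}\Omega_4\le c_0R/8$.

Choose a small constant $\sigma>0$ with $B_{3\sigma/\varepsilon'}\subset\Omega_1$. By Lemma 6, local boundedness and Poincaré's inequality, the mean of $|\nabla u|^2$ on $B_{2\sigma}(x_0)$ is at least $e^{-CN}$. Hence some lattice point $z_*\in\Omega_1$ satisfies $\|\nabla U\|_{z_*+Q_2}\ge e^{-CN}/R$. By (3.3) and (4.7), for $C_*$ large,
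$$|\nabla w(z_*)|\ge e^{-CN}/R\ge\tau^{1/8}.\tag{4.9}$$

By (4.8), $\log(|\nabla w|+\tau)$ is $1$-Lipschitz in $\Omega_4$. So $|\nabla w|+\tau\ge\tau^{1/4}$ there. For large $R$ it follows that
$$|\nabla w|\ge\tau^{1/3}\ \text{ in }\Omega_4,\qquad a_1\ge\tau^{1/2}\ \text{ on }\Omega_4\cap\mathbb Z^d.\tag{4.10}$$
The errors in (4.8) are therefore at most $\tau^{2/3}|\nabla w|$ in $\Omega_4$.

Set $\widetilde w(x)=w(\rho\Theta x)$, so that $\Delta\widetilde w(x)=\rho^2(L_0w)(\rho\Theta x)$. In $B_4$ we obtain
$$|\nabla^2\widetilde w|\le K|\nabla\widetilde w|,\qquad K|\Delta\widetilde w|+|\nabla\Delta\widetilde w|\le C''\kappa|\nabla^3\widetilde w|+|\nabla\widetilde w|,$$
where $K=C'\kappa\rho$ and $C',C''$ are independent of $\kappa$. Our choice of $\kappa$ ensures $C''\kappa\le\delta_0$.

By (4.3) and (4.9), a constant multiple of $\widetilde w$ satisfies hypothesis (1) of Proposition 4 with $CN$ in place of $N$. Also $CN\le K$ if $C_*$ is large. The proposition gives
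$$\int_{\Omega_1}\big(|\nabla^2w|/|\nabla w|\big)^3\le CN^2R^{d-2}.$$
By (4.7) and (4.10),
$$\sum_{z\in\mathbb Z^d\cap\Omega_{1/2}}\Big(\frac{a_2(z)}{a_1(z)}\Big)^3\le CN^2R^{d-2}.\tag{4.11}$$

**Step 4: conclusion.** If $r\ge c/N$, the theorem is trivial, because $E_1$ is covered by $Cr^{-d}$ balls of radius $r$.

Otherwise, since $r\ge\varepsilon$, we can choose $\varepsilon'$ comparable to $r$ and so large that the image of $B_r$ under the initial change of variables lies in $Q_{\varepsilon'}$. Then $R\ge C_*N$, provided $c$ is small.

Let $\delta'=c'\delta$ with $c'$ small. By (4.11), all but $C\delta^{-3}N^2R^{d-2}$ lattice points $z\in\Omega_{1/2}$ satisfy $a_2(z)\le\delta'a_1(z)$. At such a point, let $\xi_j$ be the mean of $D_jU$ on $z+Q_2$. Applying (3.8) to $D_jU(z+\cdot)$ gives
$$a_1\le C(|\xi|+a_2)+\tau.$$
By (4.10), this implies $0<a_1\le C|\xi|$. Then (3.4) gives
$$\|\nabla U-\nabla\ell_\xi\|_{z+Q_2}\le Ca_2\le C\delta'|\xi|.$$
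So every point of $x_0+\varepsilon'(z+Q_1)$ is $(\delta,r)$-regular.

The cubes $x_0+\varepsilon'(z+Q_1)$ with $z\in\mathbb Z^d\cap\Omega_{1/2}$ cover a ball of fixed radius about $x_0$. Covering $E_1$ by a bounded number of such balls proves Theorem 2. ∎

## 5. Proofs of Theorem 1 and Corollary 3

**Proof of Theorem 1(a).** For Hölder continuous periodic $A$, the Avellaneda–Lin estimate [AL] states that every solution $v$ in $B_r(x)$ satisfies
$$|\nabla v(x)|^2\le\frac C{|B_r|}\int_{B_r(x)}|\nabla v|^2,$$
with $C$ independent of $\varepsilon$ and $r$. At a $(\delta,r)$-regular point, apply this to $v=u-\ell^\varepsilon_\xi$. We get $|\nabla u(x)-\nabla\ell_\xi^\varepsilon(x)|\le C\delta|\xi|$.

On the other hand, (1.3) and the boundedness of $\nabla\chi$ give $|\nabla\ell^\varepsilon_\xi|\ge c|\xi|$. So for a fixed small $\delta$, no regular point is critical. By Theorem 2,
$$\mathcal C(u)\cap E_1\ \text{ is covered by }CN^2r^{2-d}\text{ balls of radius }r\qquad(\varepsilon\le r\le1).\tag{5.1}$$
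This proves (a). ∎

**Proof of Corollary 3.** For $A=I$ we may take $\varepsilon=r$. Let $\delta$ be a small dimensional constant. At a $(\delta,r)$-regular point, interior estimates give $|\nabla u|\ge|\xi|/2\ge r|\nabla^2u|$. Apply Theorem 2. ∎

**Proof of Theorem 1(b).** We use two known facts about nonconstant solutions $v$ in $B_4$ of a uniformly elliptic divergence-form equation with Lipschitz coefficients. The skew part of the coefficient matrix contributes a bounded drift, which both results allow. The constants depend on $d$ and on the ellipticity and Lipschitz bounds.

- The three-ball inequality (see [GL]): for some $\alpha\in(0,1)$,
$$\sup_{B_2}|v|\le C\big(\sup_{B_1}|v|\big)^\alpha\big(\sup_{B_4}|v|\big)^{1-\alpha}.$$
- The Naber–Valtorta estimate [NV, Theorem 1.1], with the frequency expressed through the doubling index: if $\operatorname{osc}_{B_4}v\le e^\Lambda\operatorname{osc}_{B_1}v$ with $\Lambda\ge1$, then
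$$|B_t(\mathcal C(v)\cap B_1)|\le e^{C\Lambda^2}t^2\qquad(0<t\le1).$$

Fix $x_0\in E_1$. Suppose first that $N\varepsilon$ is small, and run Steps 1–3 of Section 4 with $\varepsilon'=\varepsilon$. We claim that, for some integer $L$ with $10\le L\le CN$,
$$\operatorname{osc}_{Q_{2L}}U\le e^{CN}\operatorname{osc}_{Q_{L+2}}U.\tag{5.2}$$

By (4.2), (4.4) and (4.10), for $j\ge1$,
$$a_j(0)\le2^{1-j}a_1(0)+\min(2\tau,C10^{-j})\le C2^{-j}a_1(0).$$
Let $\mathcal M(t)=\max\{|\nabla w(x)|:x\in\mathbb C^d,\ |x|_\infty\le t\}$. For $\zeta\in\mathbb C$ we have $\sum_b|\binom\zeta b|2^{-b}\le2^{|\zeta|}$. So (4.5) and Cauchy's estimate give $\mathcal M(N)\le e^{CN}a_1(0)$.

By Hadamard's three-circle theorem, $\log\mathcal M(t)$ is convex in $\log t$. By (4.3) and (4.9), $\mathcal M(m/2)\le e^{CN}\mathcal M(m/4)$. Hence the slope of this convex function is at most $CN$ for $t\le m/4$. Therefore
$$a_1(z)\le\mathcal M(|z|_\infty+1)\le(2+|z|_\infty/N)^{CN}a_1(0)\qquad(|z|_\infty\le m/8).\tag{5.3}$$

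The definition of $H$ gives
$$a_1(0)^2\le C\sum_{|z|_\infty\le R}e^{-2\kappa|z|_1}\|DU\|_{z+Q_1}^2.$$
Take $L=\lceil C_1N\rceil$ with $C_1$ large, and increase $C_*$ so that $2L\le m/8$. By (5.3), the terms with $L\le|z|_\infty\le m/8$ contribute at most $a_1(0)^2/4$. The terms with $|z|_\infty>m/8$ contribute at most $C\tau^2$, which is at most $a_1(0)^2/4$ by (4.10). Thus
$$a_1(0)\le C\operatorname{osc}_{Q_{L+2}}U.$$
Conversely, local boundedness, Poincaré's inequality, (3.3) and (5.3) give
$$\operatorname{osc}_{Q_{2L}}U\le C\sum_{|z|_\infty\le2L}a_1(z)\le e^{CN}a_1(0).$$
This proves (5.2).

Let $r_0=c\varepsilon$ with $c$ small. We use (5.2) when $N\varepsilon$ is small, and (3.1) otherwise. In both cases there are a constant multiple $v$ of $u-u(x_0)$ and a point $x^*$ such that:

- $|x^*-x_0|\le CN\varepsilon$ and $|v(x^*)|\ge e^{-CN}$;
- $|v|\le1$ on the $4r_0$-neighborhood of the segment $[x_0,x^*]$.

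After rescaling by $r_0$, the Lipschitz constant of the coefficients is bounded. Applying the three-ball inequality at most $CN$ times along the segment gives $\sup_{B_{r_0}(x_0)}|v|\ge\exp(-e^{CN})$. Since $v(x_0)=0$, the Naber–Valtorta estimate applies with $\Lambda=e^{CN}$. It gives
$$|B_r(\mathcal C(u)\cap B_{r_0}(x_0))|\le\exp(e^{CN})\,r^2\varepsilon^{d-2}\qquad(0<r\le r_0).$$

By (5.1), $\mathcal C(u)\cap E_1$ is covered by $CN^2\varepsilon^{2-d}$ balls of radius $r_0$ centered in $E_1$. Summing over them proves the volume bound for $r\le r_0$. For $r\ge r_0$ it follows from part (a), applied with radius $\max(r,\varepsilon)$. Letting $r\to0$ gives the Hausdorff bound. ∎
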